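\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cond}[thm]{Condition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\vep}{\varepsilon}
\newcommand{\ti}{\widetilde}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\js}[2]{\Bigl(\frac{#1}{#2}\Bigr)}

\begin{document}

\title[Biquadratic zeta functions]
{The mean value of the zeta functions of biquadratic fields at the central point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find an asymptotic formula, with a power saving error term, for the sum of
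$\zeta_K(1/2)$ over the biquadratic fields $K$ of bounded discriminant.
No weights are attached to the fields and no hypothesis is assumed.
The method also gives an unweighted form of Chinta's mean value theorem.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

By a biquadratic field we mean a Galois extension $K$ of $\Q$ with group
$(\Z/2\Z)^2$. We write $\Delta_K$ for its discriminant and $\zeta_K(s)$ for its
Dedekind zeta function. If $D_1,D_2,D_3$ are the discriminants of the quadratic
subfields of $K$ then
\begin{equation}\label{factor}
\Delta_K=D_1D_2D_3,\qquad
\zeta_K(s)=\zeta(s)L(s,\chi_{D_1})L(s,\chi_{D_2})L(s,\chi_{D_3}).
\end{equation}
The purpose of this paper is to determine the mean value of $\zeta_K(1/2)$ when
the fields are ordered by $\Delta_K$.

Our most general results are Theorem \ref{continuation} and Proposition
\ref{polar}, which concern a Dirichlet series in three variables. Here we state
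their consequences for mean values. Let $\cF_+$ and $\cF_-$ be the sets of real and
of imaginary biquadratic fields, and put $c_+=1/4$, $c_-=3/4$. For a prime $p$ let
\[
E_p=\begin{cases}
(1-p^{-1})^3\bigl(1+p^{-3/2}+3p^{-1}(1-p^{-1})^2\bigr)&\text{if $p$ is odd},\\
(91+16\sqrt2)/512&\text{if $p=2$}.
\end{cases}
\]

\begin{thm}\label{main1}
There are a constant $\delta>0$ and polynomials $P_\pm$ of degree five such that
\[
\sum_{\substack{K\in\cF_\pm\\ \Delta_K\le X}}\zeta_K(1/2)
=X^{1/2}P_\pm(\log X)+O(X^{1/2-\delta}).
\]
The leading coefficient of $P_\pm$ is
$\frac{7}{92160}\,c_\pm\,\zeta(1/2)\prod_pE_p$. Moreover, if $\Phi$ is a smooth
function with compact support in $(0,\infty)$ then, for every $\vep>0$,
\[
\sum_{K\in\cF_\pm}\zeta_K(1/2)\Phi(\Delta_K/X)
=\int_0^\infty\Phi(t/X)\,d\bigl(t^{1/2}P_\pm(\log t)\bigr)+O(X^{9/20+\vep}).
\]
\end{thm}

\begin{thm}\label{main2}
Let $\Phi$ be as above, with non-zero integral. There is a polynomial $Q_\Phi$ of
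degree four such that, for every $\vep>0$,
\[
\sum_{D_1,D_2}\zeta_{\Q(\sqrt{D_1},\sqrt{D_2})}(1/2)\,\Phi(|D_1D_2|/X)
=XQ_\Phi(\log X)+O(X^{9/10+\vep}),
\]
where $(D_1,D_2)$ runs through the pairs of distinct discriminants of quadratic
fields.
\end{thm}

The number of fields in Theorem \ref{main1} has order $X^{1/2}(\log X)^2$ by
Baily \cite{baily}, so the mean of $\zeta_K(1/2)$ is asymptotic to a negative
multiple of $(\log X)^3$. We shall also see that $\gg X^{1/2-\vep}$ of these
fields have $\zeta_K(1/2)<0$ (Corollary \ref{negative}).

For quadratic fields the corresponding problem was solved by Jutila
\cite{jutila}. Non-Galois cubic fields have been studied by Shankar, S\"odergren
and Templier \cite{sst}. The earlier work closest to ours is that of Chinta
\cite{chinta}. He found an asymptotic formula of order $X(\log X)^4$ for a
smoothed sum of $L(1/2,\chi_{d_1})L(1/2,\chi_{d_2})L(1/2,\chi_{d_1d_2})$ with
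$d_1d_2$ of size $X$. In his sum $d_1$ and $d_2$ need not be square free, and each
term carries a weight which is dictated by the functional equations of a multiple
Dirichlet series. Theorem \ref{main2} is the analogue of his result in which
these weights and repetitions are absent.

Ordering by $\Delta_K$ changes the nature of the problem. Apart from signs and
powers of $2$ we have $D_1=a_2a_3$, $D_2=a_1a_3$, $D_3=a_1a_2$ and
$\Delta_K=(a_1a_2a_3)^2$. If we expand $L(s,\chi_{D_i})$ as a sum over $n_i$, then
$a_i$ and $n_j$ are linked by a Jacobi symbol whenever $i\ne j$. The six variables
therefore form a hexagon, the Dynkin diagram of the affine root system
$\ti A_5$. In Chinta's ordering the common factor $a_3$ is usually bounded. What
remains of the hexagon is then the diagram $A_5$, whose Weyl group is finite.

Finiteness of the Weyl group is what permits the method of multiple Dirichlet
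series to produce a power saving (see \cite{dgh}). Series of affine type have been
continued over rational function fields by Bucur and Diaconu \cite{bd} and by
Whitehead \cite{whitehead}. Over $\Q$ the best known affine problem is the fourth
moment of quadratic $L$-functions. Shen and Stucky \cite{ss}, following Li
\cite{li}, obtained its asymptotic formula with a logarithmic saving. We do not
know of an earlier power saving over a number field for a central moment of
affine type.

To describe the proof, suppose that $a_i$ has size $A_i$, where
$A_1\ge A_2\ge A_3$. The usual approach is Poisson summation in $a_1$. Even if the
$L$-functions in the dual sum are bounded by the Lindel\"of hypothesis, this
leaves a relative error of about $(A_2A_3/A_1^2)^{1/4}$, which is of no use when
the $A_i$ are comparable. We combine three estimates.
\begin{itemize}
\item[(1)] When $A_1$ is dominant we use Poisson summation, in the manner of
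Soundararajan \cite{sound} and Soundararajan--Young \cite{sy}.
\item[(2)] When the square free parts of the $n_i$ are small we sum over all three
$a_i$ at once by Mellin inversion.
\item[(3)] In the remaining range we regard the sum as the trace of a product of
three matrices. Heath-Brown's large sieve \cite{hb} bounds the operator norm of one
of them and the Hilbert--Schmidt norms of the other two.
\end{itemize}
It is the third estimate which gives a saving when the $A_i$ are comparable. The
idea of exploiting pairs of variables linked by a Jacobi symbol comes from
Heath-Brown \cite{hbselmer} and Fouvry--Kl\"uners \cite{fk}.

The paper is arranged as follows. Section \ref{notation} fixes notation, and
section \ref{review} collects the known results which we need. In section
\ref{plan} we introduce the triple Dirichlet series and state two conditions on
sums over boxes. From them we derive its continuation and its leading
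singularity. Theorems \ref{main1} and \ref{main2} are deduced in section
\ref{final}. The first condition is verified in sections
\ref{diagonal}--\ref{balanced} and the second in section \ref{local}.

\section{Notation}\label{notation}

Whenever $i,j,l$ occur together, $\{i,j,l\}=\{1,2,3\}$. The letters
$a_i,n_i,e_i,m_i$ denote odd positive integers. A star on a sum restricts it to
odd square free positive integers. We write $n=\square$ if $n$ is a square, and
$[P]$ is $1$ or $0$ according as the statement $P$ is true or false. For a
non-zero integer $d$, $\chi_d$ is the primitive character attached to
$\Q(\sqrt d)$; it is trivial if $d$ is a square. For odd $n$ we put
\[
\rho(n)=\pi^{-2}\prod_{p\mid n}\frac p{p+1}.
\]
This is the density of the square free integers which are prime to $n$ and lie in
a given odd class modulo $8$.

The Mellin and Fourier transforms are
$\ti\phi(s)=\int_0^\infty\phi(x)x^{s-1}dx$ and
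$\widehat\phi(y)=\int\phi(x)e^{-2\pi ixy}dx$. A \emph{test function} is a smooth
function supported in $[1/2,2]$, and $\|\phi\|_J$ is the maximum of the absolute
values of its derivatives of order at most $J$. If $f(u)$ is holomorphic near the
origin of $\mathbb C^3$ then $\langle f\rangle$ is the coefficient of $u_1u_2u_3$
in its Taylor series. We always put $v_i=(u_j+u_l)/2$.

For a matrix $M$ let $\|M\|$ be the operator norm and $\|M\|_2$ the
Hilbert--Schmidt norm. By Cauchy's inequality,
\begin{equation}\label{trace}
|\tr(MM'M'')|\le\|M\|\,\|M'\|_2\|M''\|_2\le\|M\|_2\|M'\|_2\|M''\|_2 .
\end{equation}

The symbol $\vep$ stands for an arbitrarily small positive number, not always the
same, on which implied constants may depend. In placing contours we use a small
fixed $\eta>0$. It is chosen in terms of the final $\vep$, and factors
$Y^{O(\eta)}$ are absorbed into $Y^\vep$.

\section{A review of biquadratic fields and quadratic characters}\label{review}

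For odd $a>0$ let $a^*=\pm a$, with the sign chosen so that $a^*\equiv1\;(4)$.

\begin{defn}
A \emph{type} $\tau$ consists of $\delta_1,\delta_2,\delta_3\in\{1,-4,8,-8\}$
whose product is a square, together with odd classes $r_1,r_2,r_3$ modulo $8$.
We let $\cA_\tau$ be the set of $a=(a_1,a_2,a_3)$ such that $a_i\equiv r_i\;(8)$,
$a_1a_2a_3$ is square free, and none of the numbers $D_i=\delta_ia_j^*a_l^*$ is
equal to $1$.
\end{defn}

\begin{lem}\label{param}
The pairs $(\tau,a)$ with $a\in\cA_\tau$ correspond bijectively to the biquadratic
fields with an ordering of their quadratic subfields, the $D_i$ being the
discriminants of these subfields.
\end{lem}
\begin{proof}
A fundamental discriminant is uniquely of the form $\delta m^*$ with
$\delta\in\{1,-4,8,-8\}$ and $m$ odd and square free. Three of them, all different
from $1$, belong to a biquadratic field if and only if their product is a square.
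In that case each odd prime divides none or exactly two of them, and $a_i$ must
be the product of the odd primes dividing both $D_j$ and $D_l$. Since
$m\mapsto m^*$ is multiplicative, the lemma follows.
\end{proof}

The numbers $d_i=D_i/(a_ja_l)$ and $t_i=\chi_{D_i}(2)$ depend only on $\tau$, and
$d_1d_2d_3$ is a square. Let $\kappa_i=0$ if $d_i>0$ and $\kappa_i=1$ otherwise.
We define
\[
\gamma_i(u)=\frac{2(1-4u^2)e^{u^2}}{1-t_i2^{-1/2-u}}
\Bigl(\frac{|d_i|}{\pi}\Bigr)^{u/2}
\frac{\Gamma((1+2\kappa_i+2u)/4)}{\Gamma((1+2\kappa_i)/4)}.
\]
This function is holomorphic for $\re(u)>-1/2$, decays rapidly on vertical lines
and vanishes at $u=1/2$. For $x>0$ and any odd $m\ge1$ put
\[
V_i(x)=\frac1{2\pi i}\int_{(1)}\gamma_i(u)x^{-u}\frac{du}u,\qquad
\cL_i(m)=\sum_{n\text{ odd}}\js{d_im}{n}\frac1{\sqrt n}V_i\Bigl(\frac n{\sqrt m}\Bigr).
\]
Then $V_i(x)\ll(1+x)^{-J}$ for every $J$. The approximate functional equation
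(\cite{ik}, Theorem 5.3), with the Euler factor at $2$ placed in $\gamma_i$, reads
\begin{equation}\label{afe}
L(1/2,\chi_{D_i})=\cL_i(a_ja_l)\qquad(D_i\ne1).
\end{equation}

The following is contained in Theorems 1 and 2 of \cite{hb}.

\begin{thm}[Heath-Brown]\label{sieve}
For any complex numbers $c_n$,
\[
\sideset{}{^*}\sum_{m\le M}\Bigl|\sideset{}{^*}\sum_{n\le N}c_n\js nm\Bigr|^2
\ll(MN)^\vep(M+N)\sum|c_n|^2 .
\]
Also $\sum_\chi|L(1/2+it,\chi)|^4\ll(Q(1+|t|))^{1+\vep}$, where $\chi$ runs through
the primitive quadratic characters of conductor at most $Q$.
\end{thm}

By duality the first inequality also holds with the Jacobi symbol inverted. The
second extends to all real parts $\sigma\ge1/2$ by the Phragm\'en--Lindel\"of
principle. A character of conductor $f$ equals $\chi_d$ for $O(\sqrt{Q/f})$
integers $|d|\le Q$, and so
\begin{equation}\label{fourth}
\sum_{0<|d|\le Q,\ d\ne\square}|L(\sigma+it,\chi_d)|^4\ll(Q(1+|t|))^{1+\vep}
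\qquad(\sigma\ge1/2).
\end{equation}
We define
\[
\Lambda(d)=1+\sum_{b\in\{\pm1,\pm2\}}\int_{-\infty}^\infty
|L(1/2+\eta+it,\chi_{bd})|\frac{dt}{(1+|t|)^3}.
\]
Note that $\Lambda(d)$ is unchanged when $d$ is multiplied by $-1$, by $2$ or by a
square. From (\ref{fourth}), the convexity bound for $\zeta(s)$ and H\"older's
inequality we get
\begin{equation}\label{lambda}
\sum_{0<|d|\le Q}\Lambda(d)^4\ll Q^{1+\vep}.
\end{equation}

For odd $n$ let $\epsilon_n=1$ or $\sqrt{-1}$ according as $n\equiv1$ or $3\;(4)$,
and put $G_k(n)=\epsilon_n^{-1}\sum_{b\,(n)}(\frac bn)e^{2\pi ikb/n}$. By Lemma 2.3
of \cite{sound}, $G_k(n)$ is multiplicative in $n$ and
$G_0(n)=[n=\square]\varphi(n)$. Moreover, if $k\ne0$ and $p^\alpha\,\|\,k$ then
\begin{equation}\label{gauss}
G_k(p^\beta)=0\ \text{ for }\beta\ge\alpha+2,\qquad
G_k(p)=\js kp\sqrt p\ \text{ if }\alpha=0 .
\end{equation}
Poisson summation modulo $8n$ gives, for smooth compactly supported $\Psi$,
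\begin{equation}\label{poisson}
\sum_{b\equiv r\,(8)}\js bn\Psi(b)=\frac1{8n}\sum_{k\in\Z}
\epsilon_n\js2n e^{2\pi ikrn/8}\,G_k(n)\widehat\Psi\Bigl(\frac k{8n}\Bigr).
\end{equation}

\section{The continuation theorem and the formulation of its proof}\label{plan}

We fix a type $\tau$. For $a\in\cA_\tau$ let
$F(a)=\prod_iL(1/2,\chi_{D_i})$, and define
\[
Z_\tau(w)=\sum_{a\in\cA_\tau}F(a)a_1^{-w_1}a_2^{-w_2}a_3^{-w_3}.
\]
Given $A_1,A_2,A_3\ge1/2$ and test functions $\phi_1,\phi_2,\phi_3$ we put
\[
Y=A_1A_2A_3,\qquad S=S(A_1,A_2,A_3)=\sum_{a\in\cA_\tau}F(a)\prod_i\phi_i(a_i/A_i).
\]
Apply (\ref{trace}) to the matrices with entries $|L(1/2,\chi_{D_i})|^2$, and use
(\ref{fourth}) with the divisor bound. This gives
\begin{equation}\label{square}
\sum_{a\in\cA_\tau,\ a_i\le2A_i}|F(a)|^2\ll Y^{1+\vep}.
\end{equation}
In particular $Z_\tau(w)$ converges absolutely when every $\re(w_i)>1$.

The next condition will be established, for all types, in sections
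\ref{diagonal}--\ref{balanced}.

\begin{cond}\label{boxcond}
For every $\vep>0$ there is a $J$ such that
$S\ll Y^{9/10+\vep}\prod_i\|\phi_i\|_J$ whenever each $\ti\phi_i(s)$ vanishes to
order at least three at $s=1$.
\end{cond}

To state the second condition, write $y_i=p^{-1/2-u_i}$ and
\begin{align*}
R_p(u)&=(1-p^{-1})^2\bigl(1+y_1y_2y_3+p^{-1}(1-y_3^2)(2-y_1^2-y_2^2)\bigr),\\
R_p'(u)&=(1-p^{-1})^2(1-y_1^2)(1-y_2^2).
\end{align*}
For odd square free $c$ let
\[
R(u;c)=\frac1{64}\prod_i(1-2^{-1-2u_i})\prod_{p\nmid2c}R_p(u)\prod_{p\mid c}R_p'(u).
\]
If all $\re(u_i)\ge-1/8$ then $R_p(u)=1+O(p^{-9/8})$, so $R(u;c)$ is holomorphic
and bounded there. The function $B(u)=\prod_iu_i\gamma_i(u_i)\zeta(1+2u_i)$ is
holomorphic near the origin, and $B(0)=\prod_i(1-t_i2^{-1/2})^{-1}$. We set
\[
P_c(x,y)=\bigl\langle B(u)R(u;c)x^{v_1}y^{v_2}c^{v_3}\bigr\rangle,
\]
which is a polynomial in $\log x$ and $\log y$. The following will be established,
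again for all types, in section \ref{local}.

\begin{cond}\label{maincond}
Fix a square free $c\equiv r_3\;(8)$ and test functions $\phi_1,\phi_2$. As
$A_2\to\infty$ with $A_2^2\le A_1\le A_2^3$,
\[
\sum_{\substack{a\in\cA_\tau\\ a_3=c}}F(a)\phi_1\Bigl(\frac{a_1}{A_1}\Bigr)
\phi_2\Bigl(\frac{a_2}{A_2}\Bigr)
=\iint P_c(x,y)\phi_1\Bigl(\frac x{A_1}\Bigr)\phi_2\Bigl(\frac y{A_2}\Bigr)dx\,dy
+o(A_1A_2).
\]
\end{cond}

We assume both conditions until the end of section \ref{final}.

\begin{thm}\label{continuation}
The function $\prod_i(w_i-1)^3Z_\tau(w)$ extends holomorphically to the region in
which every $\re(w_i)>9/10$. It grows at most polynomially in the imaginary parts
when the real parts stay in a compact set.
\end{thm}
\begin{proof}
If all $\re(w_i)>1$ then
\[
\prod_i\ti\phi_i(w_i)\cdot Z_\tau(w)=\int_{[1/2,\infty)^3}S(A_1,A_2,A_3)
\prod_iA_i^{-w_i}\frac{dA_i}{A_i}.
\]
Fix a test function $\phi\ge0$ which is not zero. For real numbers $\theta_i$ take
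$\phi_i=(-x\frac d{dx}-1)^3(\phi(x)x^{-\sqrt{-1}\theta_i})$, so that
$\ti\phi_i(s)=(s-1)^3\ti\phi(s-\sqrt{-1}\theta_i)$. By Condition \ref{boxcond} the
integral is holomorphic in the stated region and is bounded by a polynomial in the
$|\theta_i|$. Since $\ti\phi$ is positive on the real axis, the theorem follows on
taking $\theta_i$ to be the imaginary parts of the point under consideration.
\end{proof}

Put $x_i=w_i-1$ and
\begin{equation}\label{ctau}
C_\tau=2^{-12}\prod_i(1-t_i2^{-1/2})^{-1}\prod_{p\ne2}E_p .
\end{equation}

\begin{prop}\label{polar}
\begin{enumerate}
\item The Laurent series of $Z_\tau$ at $(1,1,1)$ has no term of total degree less
than $-6$ in the $x_i$. The terms of degree $-6$ are
\[
\frac{C_\tau}{4x_1x_2x_3}\Bigl(\frac1{x_1x_2x_3}+\sum_{i\ne j}\frac1{x_i^2x_j}\Bigr).
\]
\item The function $Z_\tau(s,s,2s)$ has a pole of order five at $s=1$, with
positive leading coefficient.
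\end{enumerate}
\end{prop}
\begin{proof}
Write $Z_\tau=\sum_cZ_c(w_1,w_2)c^{-w_3}$. Let $\psi$ be smooth, supported in
$(-1/2,1/2)$ and such that $\psi(0)=1$. We recover $Z_c$ by integrating $Z_\tau$
along $\re(w_3)=2$ against the Mellin transform of $\psi(x-c)$. Hence
$x_1^3x_2^3Z_c$ is holomorphic for $\re(w_1),\re(w_2)>9/10$, with polynomial growth
in $c$ and in the imaginary parts. The expansion of $Z_\tau$ therefore remains
valid near $w_1=w_2=1$ when $\re(w_3)$ is large.

Let a superscript $-$ denote the part of a Laurent series which has negative
degree in both $x_1$ and $x_2$. There is a unique polynomial $P^*_c$ in
$\log x,\log y$ with
$Z_c^-=\int_1^\infty\!\int_1^\infty P_c^*(x,y)x^{-w_1}y^{-w_2}dx\,dy$. Mellin
inversion and a shift of both contours to real part $19/20$ show that the formula
of Condition \ref{maincond} holds with $P_c^*$ in place of $P_c$. Take
$\phi_1,\phi_2$ with positive integrals. If $P_c^*-P_c$ were not zero, its
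homogeneous part of highest degree would vanish on an open cone, which is absurd.
So $P_c^*=P_c$, and summation over $c$ gives
\begin{equation}\label{minus}
Z_\tau^-=\Bigl\langle\frac{B(u)\,U(u,w_3-v_3)}{(x_1-v_1)(x_2-v_2)}\Bigr\rangle,
\qquad U(u,z)=\sideset{}{^*}\sum_{c\equiv r_3\,(8)}R(u;c)c^{-z}.
\end{equation}
If $\omega$ runs through the characters modulo $8$ then
\[
U(u,z)=\frac1{256}\prod_i(1-2^{-1-2u_i})\sum_\omega\omega(r_3)
\prod_{p\ne2}\bigl(R_p(u)+\omega(p)R'_p(u)p^{-z}\bigr).
\]
For $|u_i|<1/8$, each product over $p$ is $L(z,\omega)$ times a product which
converges absolutely for $\re(z)>1/2$. Thus $(z-1)U(u,z)$ is holomorphic there, and
(\ref{minus}) persists for $\re(w_3)>9/10$. We have
$(1-p^{-1})(R_p(0)+p^{-1}R'_p(0))=E_p$, so the residue of $B(0)U(0,z)$ at $z=1$ is
$C_\tau$.

Near $x=0$ we can now write (\ref{minus}) as
$\langle H(u,x_3)\prod_i(x_i-v_i)^{-1}\rangle$, where $H$ is holomorphic and
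$H(0,0)=C_\tau$. Expand $(x_i-v_i)^{-1}=\sum_{\nu_i\ge0}v_i^{\nu_i}x_i^{-\nu_i-1}$.
Only $\nu_1+\nu_2+\nu_3\le3$ contributes. When this sum is $3$, the number
$\langle v_1^{\nu_1}v_2^{\nu_2}v_3^{\nu_3}\rangle$ is $0$ if some $\nu_i=3$ and is
$1/4$ otherwise. This proves (1) for $Z_\tau^-$. Since each variable occurs with
degree at least $-3$, a term of $Z_\tau$ of total degree less than $-3$ has
negative degree in at least two variables. A permutation of the indices merely
permutes the types, and so (1) holds for $Z_\tau$.

At the point $(1,1,2)$ the terms outside $Z_\tau^-$ again have degree at least
$-3$. The same expansion shows that the lowest terms of (\ref{minus}) are
$\frac14B(0)U(0,2)(x_1^{-3}x_2^{-2}+x_1^{-2}x_2^{-3})$. As $B(0)$ and all $R(0;c)$
are positive, (2) follows.
\end{proof}

\section{The mean value theorem}\label{final}

We say that $\tau$ has sign $+$ if all $d_i>0$, and sign $-$ otherwise. This is
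the sign of the corresponding fields.

\begin{lem}\label{dyadic}
The sum of $(d_1d_2d_3)^{-1/2}C_\tau$ over the types of sign $\pm$ is
$c_\pm\prod_pE_p$.
\end{lem}
\begin{proof}
To give $r_i$ is to give, independently, the sign of $a_i^*$ and the value of
$\chi_{a_i^*}(2)$. For fixed $\delta_i$, two of the eight choices of signs make
all $d_i$ positive, and $(d_1d_2d_3)^{-1/2}C_\tau$ does not depend on these
choices. This accounts for $c_\pm$. The table gives the mean of
$\prod_i(1-t_i2^{-1/2})^{-1}$ over the $64$ triples $(r_i)$.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$(\delta_i)$ up to order & Number & $(d_1d_2d_3)^{-1/2}$ & Mean\\
\hline\hline
$(1,1,1)$ & $1$ & $1$ & $8+2\sqrt2$\\
$(1,-4,-4)$ & $3$ & $1/4$ & $2$\\
$(1,8,8)$, $(1,-8,-8)$ & $6$ & $1/8$ & $2$\\
$(-4,8,-8)$ & $6$ & $1/16$ & $1$\\
\hline
\end{tabular}
\end{center}
The weighted total is $91/8+2\sqrt2$. Multiplying by $64\cdot2^{-12}$ we get $E_2$.
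\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By (\ref{factor}) and Lemma \ref{param},
\[
\xi_\pm(s)=\sum_{K\in\cF_\pm}\zeta_K(1/2)\Delta_K^{-s/2}
=\frac{\zeta(1/2)}6\sum_{\tau\text{ of sign }\pm}(d_1d_2d_3)^{-s/2}Z_\tau(s,s,s).
\]
By Theorem \ref{continuation}, $\xi_\pm(s)$ is meromorphic of polynomial growth for
$\re(s)>9/10$, and its only pole is $s=1$. By Proposition \ref{polar} and Lemma
\ref{dyadic} this pole has order six, with leading coefficient
$\frac7{24}c_\pm\zeta(1/2)\prod_pE_p$. Define $X^{1/2}P_\pm(\log X)$ to be the
residue of $\xi_\pm(s)X^{s/2}/s$ at $s=1$. Since $24\cdot5!\cdot2^5=92160$, the
leading coefficient of $P_\pm$ is as stated. The smoothed formula follows by Mellin
inversion and a shift to $\re(s)=9/10+\vep$.

Next, (\ref{square}) gives
\begin{equation}\label{squareK}
\sum_{\Delta_K\le X}\zeta_K(1/2)^2\ll X^{1/2+\vep}.
\end{equation}
Let $X^{-1/2}<\theta<1$. Choose a smooth $\Phi$ which is $1$ on $[0,1]$ and $0$ on
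$[1+\theta,\infty)$, with $\Phi^{(J)}\ll\theta^{-J}$ for all $J\ge0$. A shift to
$\re(s)=19/20$ shows that the sum smoothed by $\Phi$ is
\[
X^{1/2}P_\pm(\log X)+O(\theta X^{1/2+\vep}+\theta^{-J}X^{19/40})
\]
for an absolute constant $J$. The number $\Delta_K^{1/2}$ is an integer, and each
value occurs $O(X^\vep)$ times. So there are $O(\theta X^{1/2+\vep})$ fields with
$X<\Delta_K\le(1+\theta)X$, and by (\ref{squareK}) they contribute
$O(\theta^{1/2}X^{1/2+\vep})$. We finish by taking $\theta$ to be a small negative
power of $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We have $|D_1D_2|=|d_1d_2|a_1a_2a_3^2$. The Dirichlet series to be considered is
therefore $\zeta(1/2)\sum_\tau|d_1d_2|^{-s}Z_\tau(s,s,2s)$. Apply Theorem
\ref{continuation} and part (2) of Proposition \ref{polar}.
\end{proof}

\begin{cor}\label{negative}
For large $X$, each of $\cF_+$ and $\cF_-$ contains $\gg X^{1/2-\vep}$ fields with
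$\Delta_K\le X$ and $\zeta_K(1/2)<0$.
\end{cor}
\begin{proof}
As $\zeta(1/2)<0$, the sum of $|\zeta_K(1/2)|$ over these fields is $\gg X^{1/2}$.
Now use Cauchy's inequality and (\ref{squareK}).
\end{proof}

\section{The diagonal terms}\label{diagonal}

We now begin to verify Condition \ref{boxcond}. After permuting the indices we may
suppose that $A_1\ge A_2\ge A_3$. We may also suppose that $A_1>2$, so that
$D_2,D_3\ne1$ automatically. Note that
\begin{equation}\label{sizes}
A_1\ge Y^{1/3},\qquad A_1A_2\ge A_1A_3\gg Y^{1/2}.
\end{equation}
Each estimate below involves only finitely many derivatives of the test functions,
and we omit the resulting factor $\prod_i\|\phi_i\|_J$. The vanishing of
$\ti\phi_1$ at $1$ is used only in Proposition \ref{diagprop}.

Let $q=a_2a_3$. We write $\sum'$ for a sum over the pairs with
$a_2\equiv r_2$, $a_3\equiv r_3\;(8)$, $A_2/2\le a_2\le2A_2$,
$A_3/2\le a_3\le2A_3$, $q$ square free and $D_1\ne1$. By (\ref{afe}),
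\begin{equation}\label{SI}
S=\sideset{}{'}\sum\phi_2(a_2/A_2)\phi_3(a_3/A_3)L(1/2,\chi_{D_1})\,I,
\end{equation}
where
\[
I=\sum_{a\equiv r_1\,(8)}\mu^2(aq)\phi_1(a/A_1)\cL_2(aa_3)\cL_3(aa_2).
\]

\begin{defn}
We put
\begin{multline*}
I^0=\sum_{n_2n_3=\square}\js{d_2a_3}{n_2}\js{d_3a_2}{n_3}
\frac{\rho(n_2n_3q)}{\sqrt{n_2n_3}}\\
\times\int_0^\infty\phi_1\Bigl(\frac x{A_1}\Bigr)
V_2\Bigl(\frac{n_2}{\sqrt{xa_3}}\Bigr)V_3\Bigl(\frac{n_3}{\sqrt{xa_2}}\Bigr)dx,
\end{multline*}
and let $S^0$ be the sum (\ref{SI}) with $I^0$ in place of $I$.
\end{defn}

\begin{prop}\label{diagprop}
If $\ti\phi_1$ vanishes to order at least three at $1$ then $S^0\ll Y^{7/8+\vep}$.
\end{prop}
\begin{proof}
Inserting the definitions of $V_2$ and $V_3$, we have
\[
I^0=\frac{A_1}{(2\pi i)^2}\int_{(2\eta)}\int_{(2\eta)}
\frac{\gamma_2(u_2)\gamma_3(u_3)}{u_2u_3}\ti\phi_1(1+v_1)
(A_1a_3)^{u_2/2}(A_1a_2)^{u_3/2}\mathcal D\,du_2\,du_3,
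\]
where $\mathcal D$ is $\rho(q)$ times a product over the odd primes. The factor at
$p$ is $(1-y_2^2)^{-1}$ if $p\mid a_2$ and $(1-y_3^2)^{-1}$ if $p\mid a_3$. If
$p\nmid2q$ it is
\[
\frac1{p+1}+\frac p{p+1}\cdot\frac{1+\chi_{D_1}(p)y_2y_3}{(1-y_2^2)(1-y_3^2)}.
\]
When multiplied by $(1-y_2^2)(1-y_3^2)(1-\chi_{D_1}(p)y_2y_3)$ this becomes
$1-y_2^2y_3^2+O((|y_2|^2+|y_3|^2)/p)$. Hence
\[
\mathcal D=\zeta(1+2u_2)\zeta(1+2u_3)L(1+u_2+u_3,\chi_{D_1})H(u_2,u_3),
\]
where $H$ is holomorphic and $O(q^\vep)$ as long as $u_2$, $u_3$ and $u_2+u_3$ have
real part at least $-1/2+\eta$. The $L$-function is entire because $D_1\ne1$.

Move $u_2$ to real part $-1/2+2\eta$, and write the residue at $u_2=0$ as an
integral over $|u_2|=\eta$. In this residue move $u_3$ to real part $-1/2+2\eta$.
Both poles have order at most two, so the double residue is the coefficient of
$u_2u_3$ in a holomorphic multiple of $\ti\phi_1(1+v_1)$. By hypothesis it is zero.
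In the two remaining integrals, $(A_1a_3)^{u_2/2}(A_1a_2)^{u_3/2}$ is
$O(Y^\vep(A_1A_3)^{-1/4})$ and $\re(1+u_2+u_3)>1/2$. Summing over $a_2,a_3$ by
Cauchy's inequality and (\ref{fourth}), we get
$S^0\ll Y^{1+\vep}(A_1A_3)^{-1/4}$. Now use (\ref{sizes}).
\end{proof}

\section{The estimate for unbalanced boxes}\label{unbalanced}

The aim of this section is the following proposition.

\begin{prop}\label{poissonprop}
We have $S-S^0\ll Y^{1+\vep}(A_2A_3/A_1^2)^{1/8}$.
\end{prop}

We write $A=A_1$. The $L$-functions which we meet will be bounded in terms of
\[
\Omega=\Omega(a_2,a_3)=\sum_{g\mid q}\sum_{k\ne0}
\frac{\Lambda(kga_2)\Lambda(kga_3)}{|k|^{1+\eta/2}}.
\]
The term $g=a_2$, $k=1$ shows that $\Omega\ge\Lambda(q)\ge1$.

\begin{lem}\label{omega}
We have $\sum'\Omega^2\ll Y^\vep A_2A_3$.
\end{lem}
\begin{proof}
By Cauchy's inequality,
\[
\Omega^2\ll Y^\vep\sum_{g,k}\bigl(\Lambda(kga_2)^4+\Lambda(kga_3)^4\bigr)|k|^{-1-\eta/2}.
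\]
The two terms are alike and we treat the second. Write $g=g_2g_3$, $a_2=g_2b_2$ and
$a_3=g_3b_3$. Then $\Lambda(kga_3)=\Lambda(kg_2b_3)$. For given $g_2$ and $b_3$
there are $O(A_2A_3/(g_2b_3))$ possibilities for $b_2$ and $g_3$. Putting
$d=kg_2b_3$ and using the divisor bound, we see that the sum is
\[
\ll Y^\vep A_2A_3\sum_{d\ne0}\Lambda(d)^4|d|^{-1-\eta/4}.
\]
This series converges by (\ref{lambda}).
\end{proof}

Fix $a_2$ and $a_3$. Let $h$ run through the integers $gf^2$, where $g\mid q$ and
$f$ is square free and prime to $2q$. For odd $a$ we have
$\mu^2(aq)=\sum_{h\mid a}\mu(gf)$. Thus $I=\sum_h\mu(gf)I_h$, where
\[
I_h=\sum_{hb\equiv r_1\,(8)}\phi_1(hb/A)\cL_2(hba_3)\cL_3(hba_2).
\]
Expand $\cL_2$ and $\cL_3$, and apply (\ref{poisson}) to the sum over $b$ with
$n=n_2n_3$. Let $I_h^0$ be the contribution of $k=0$. Since
\[
\frac{\varphi(n)}{8n}\sum_{(h,n)=1}\frac{\mu(gf)}h=\rho(nq),
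\]
we have $I^0=\sum_h\mu(gf)I_h^0$.

\begin{lem}\label{large}
We have $|I_h|+|I_h^0|\ll Y^\vep\Omega A/h$.
\end{lem}
\begin{proof}
The bound for $I_h^0$ follows by estimating the sum over $n_2n_3=\square$
trivially. In $I_h$ we have $hb\le2A$. Write $\cL_2(hba_3)$ as an integral of
$L(1/2+u,\chi_{d_2gba_3})$, with the Euler factors at the primes dividing
$2hba_3$ removed, and move the contour to $\re(u)=\eta$. No pole is met because
$\gamma_2(1/2)=0$. Hence $\cL_2(hba_3)\ll Y^\vep\Lambda(bga_3)$. In the same way
$\cL_3(hba_2)\ll Y^\vep\Lambda(bga_2)$. It remains to sum over $b\le2A/h$.
\end{proof}

\begin{lem}\label{small}
If $f\le A$ then
$I_h-I_h^0\ll Y^\vep\Omega\,(A^{1/2}q^{1/4}+A^{3/4}f^{-1})$.
\end{lem}
\begin{proof}
The factor preceding $G_k(n)$ in (\ref{poisson}) has absolute value one and
depends only on $n$ modulo $8$. It is therefore a linear combination of the four
characters $(\frac{b_0}n)$, $b_0\in\{\pm1,\pm2\}$, with coefficients of absolute
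value at most one. Let $W_u^\pm(s)$ be the Mellin transform of
$y\mapsto\widehat{\phi_u}(\pm y)$, where $\phi_u(x)=\phi_1(x)x^{v_1}$. It is
holomorphic for $\re(s)>0$ and decays rapidly on vertical lines, with polynomial
dependence on the imaginary parts of $u_2,u_3$. By Mellin inversion,
$|I_h-I_h^0|$ is at most a constant times the sum over $b_0$ and $k\ne0$ of the
absolute values of
\begin{equation}\label{dual}
\frac Ah\iiint\frac{\gamma_2(u_2)\gamma_3(u_3)}{u_2u_3}W_u^\pm(s)
\Bigl(\frac{8h}{|k|A}\Bigr)^s(Aa_3)^{u_2/2}(Aa_2)^{u_3/2}\,
\mathcal G\,du_2\,du_3\,ds .
\end{equation}
Here $\pm$ is the sign of $k$, $\re(s)=1+\eta$ and $\re(u_2)=\re(u_3)=2$. With
$z_2=1+u_2-s$ and $z_3=1+u_3-s$, the last factor is
\[
\mathcal G=\sum_{n_2,n_3}\js{b_0d_2ha_3}{n_2}\js{b_0d_3ha_2}{n_3}
\frac{G_k(n_2n_3)}{\sqrt{n_2n_3}}\,n_2^{-z_2}n_3^{-z_3}.
\]

Let $\chi=\chi_{kb_0d_2ga_3}$ and $\chi'=\chi_{kb_0d_3ga_2}$. By (\ref{gauss}) the
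Euler factor of $\mathcal G$ at $p\nmid2khq$ is
$1+\chi(p)p^{-z_2}+\chi'(p)p^{-z_3}$. At any other odd prime it is a polynomial in
$p^{-z_2},p^{-z_3}$. If $p^\alpha\,\|\,k$ and $\re(z_2),\re(z_3)\ge1/2$, this
polynomial is $O((\alpha+2)^2)$, since $|G_k(p^\beta)|\le p^\beta$. Therefore
\[
\mathcal G=L(z_2,\chi)L(z_3,\chi')H(z_2,z_3),
\]
where $H$ is holomorphic and $O(|k|^{\eta/2}Y^\vep)$ for
$\re(z_2),\re(z_3)\ge1/2+\eta$.

Move $u_2$ and $u_3$ to real part $1/2+2\eta$, so that $z_2,z_3$ have real part
$1/2+\eta$. On the new lines (\ref{dual}) is
\[
\ll Y^\vep A^{1/2}q^{1/4}\Lambda(kga_2)\Lambda(kga_3)|k|^{-1-\eta/2},
\]
and summation over $k$ gives the first term in the lemma.

A pole is crossed if $\chi$ or $\chi'$ is trivial. They are not both trivial,
since $\chi\chi'$ is induced by $\chi_{D_1}$. Suppose that $\chi$ is trivial; the
other case is symmetric. Then $\chi'=\chi_{D_1}$, and the odd part of $|k|$ is
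$k_0$ times a square, where $k_0=ga_3/(g,a_3)^2$. The residue is taken at $u_2=s$.
In it we use $s$ and $z_3$ as variables, keep $\re(z_3)=1/2+\eta$ and move $s$ to
real part $1/2+\eta$. Then $\re(u_3)$ decreases to $2\eta$, so no further pole is
met. The residue is thus
\[
\ll Y^\vep(A/h)^{1/2}(Aa_3)^{1/4}\Lambda(q)|k|^{-1/2-\eta/2}.
\]
The sum of the last factor over the $k$ in question is $O(k_0^{-1/2})$. As
$hk_0\ge f^2a_3$, we obtain the second term in the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{poissonprop}]
Use Lemma \ref{small} for $f\le A^{1/4}q^{-1/8}$ and Lemma \ref{large} for the
other $f$. This gives $I-I^0\ll Y^\vep A^{3/4}q^{1/8}\Omega$. Insert it in
(\ref{SI}), and apply Cauchy's inequality with (\ref{fourth}) and Lemma
\ref{omega}.
\end{proof}

\section{The estimate for balanced boxes}\label{balanced}

In this section we assume that $A_2>2$, so that the requirement $D_1\ne1$ may be
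dropped as well. We first separate the variables.

Expand all the $L$-values in $S$ and $S^0$ by (\ref{afe}). With a negligible error
we may restrict to $n_i\le Y^\vep(A_jA_l)^{1/2}$. Then write each $V_i$ as an
integral over $\re(u_i)=\eta$. This replaces $\phi_i(x)$ by $\phi_i(x)x^{v_i}$,
and multiplies the terms by $\prod_iA_i^{v_i}n_i^{-u_i}$. Because the $\gamma_i$
decay rapidly, it is enough to estimate the resulting sums for fixed $u$ and
arbitrary test functions. Finally write $n_i=e_im_i^2$ with $e_i$ square free, and
divide the range of $e_i$ into intervals $[N_i,2N_i)$. The sum of
$(m_1m_2m_3)^{-1}$ and the number of intervals are $O(Y^\vep)$.

For fixed $u$, $m_i$ and $N_i$, the part of $S$ which we obtain is
\[
T=\sideset{}{^*}\sum_{e_1,e_2,e_3}\ \prod_i\frac{\alpha_i(e_i)}{\sqrt{e_i}}
\sum_{a}\mu^2(a_1a_2a_3)\prod_i\js{a_i}{e_je_l}\phi_i\Bigl(\frac{a_i}{A_i}\Bigr).
\]
Here $a_i\equiv r_i\;(8)$ and $(a_i,m_jm_l)=1$. The $\alpha_i$ are bounded by one
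and supported in $[N_i,2N_i)$, and
\begin{equation}\label{length}
N_i,\ m_i\le Y^\vep(A_jA_l)^{1/2}.
\end{equation}
The corresponding part $T^0$ of $S^0$ arises from $T$ on replacing
\[
\sum_{a_1}\mu^2(a_1a_2a_3)\js{a_1}{e_2e_3}\phi_1\Bigl(\frac{a_1}{A_1}\Bigr)
\quad\text{by}\quad
\mu^2(q)[e_2=e_3]\,\rho(e_2m_2m_3q)A_1\ti\phi_1(1).
\]
The next two lemmas hold for arbitrary $\alpha_i$, $m_i$, $N_i$ with these
properties.

\begin{lem}\label{mellin}
We have $T-T^0\ll Y^\vep\bigl((YN_1N_2N_3)^{1/2}+YA_1^{-1/2}Q_0\bigr)$, where
\[
Q_0=(N_2/A_3)^{1/2}+(N_3/A_2)^{1/2}+1 .
\]
Moreover $YA_1^{-1/2}Q_0\ll Y^{7/8+\vep}$.
\end{lem}
\begin{proof}
Detect the classes $r_i$ by characters $\omega_i$ modulo $8$, and apply Mellin
inversion to each $\phi_i$ on the line $\re(z_i)=2$. The sum over $a$ becomes
\[
\prod_{p\ne2}\Bigl(1+\sum_i[p\nmid m_jm_l]\,\omega_i(p)\js p{e_je_l}p^{-z_i}\Bigr)
=H(z)\prod_iL(z_i,\psi_i),
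\]
where $\psi_i$ is the primitive character which induces
$\omega_i(\cdot)(\frac{\cdot}{e_je_l})$. If all $\re(z_i)\ge1/2+\eta$, the Euler
factor of $H$ is bounded at the primes dividing $2\prod e_im_i$ and is
$1+O(p^{-1-2\eta})$ elsewhere. So $H$ is holomorphic and $O(Y^\vep)$ there. By
quadratic reciprocity $\psi_i=\chi_{be_je_l}$ for some $b\in\{\pm1,\pm2\}$. It can
be trivial only if $e_j=e_l$.

Move $z_1$ to real part $1/2+\eta$. The residue at $z_1=1$ gives $T^0$. In what
remains move $z_2$ and $z_3$ to the same line, keeping any residues at $1$. We get
\begin{multline*}
T-T^0\ll Y^{1+\vep}\sum_{e_1,e_2,e_3}\frac{\Lambda(e_2e_3)}{\sqrt{A_1e_1e_2e_3}}\\
\times\Bigl(\frac{\Lambda(e_1e_3)}{\sqrt{A_2}}+[e_1=e_3]\Bigr)
\Bigl(\frac{\Lambda(e_1e_2)}{\sqrt{A_3}}+[e_1=e_2]\Bigr).
\end{multline*}
By (\ref{lambda}) and the divisor bound,
$\sum_{e_j,e_l}\Lambda(e_je_l)^2\ll Y^\vep N_jN_l$. Together with (\ref{trace})
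this shows that the term with three factors $\Lambda$ contributes
$O(Y^\vep(YN_1N_2N_3)^{1/2})$. The terms containing only $[e_1=e_3]$, only
$[e_1=e_2]$, and both, give the three summands of $Q_0$ respectively. The last
assertion follows from (\ref{length}) and (\ref{sizes}).
\end{proof}

\begin{lem}\label{operator}
For each $i$ we have $|T|+|T^0|\ll Y^{1+\vep}\min(N_i,A_j,A_l)^{-1/2}$.
\end{lem}
\begin{proof}
Let $M_i$ be the matrix whose rows and columns are indexed by the odd square free
integers $a\le2A_j$ and $a'\le2A_l$, with entries
\[
M_i(a,a')=[(a,a')=1]\sideset{}{^*}\sum_e\frac{\alpha_i(e)}{\sqrt e}\js{aa'}e .
\]
There are bounded functions $\beta_i$ such that
\[
T=\sum_a\beta_1(a_1)M_3(a_1,a_2)\beta_2(a_2)M_1(a_2,a_3)\beta_3(a_3)M_2(a_3,a_1).
\]
This is the trace of a product of three matrices, so
$T\ll\|M_i\|\,\|M_j\|_2\|M_l\|_2$ by (\ref{trace}).

Grouping the entries of $M_i$ according to the square free number $aa'$, we find
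from Theorem \ref{sieve} and (\ref{length}) that $\|M_i\|_2^2\ll Y^\vep A_jA_l$.
For the operator norm let $x,x'$ be vectors, and let $x^{(g)},x'^{(g)}$ be their
restrictions to the multiples of $g$. By M\"obius inversion,
\[
\Bigl|\sum_{a,a'}x_ax'_{a'}M_i(a,a')\Bigr|\le\frac1{\sqrt{N_i}}\sum_g
\sideset{}{^*}\sum_{e\le2N_i}\Bigl|\sum_ax^{(g)}_a\js ae\Bigr|\,
\Bigl|\sum_{a'}x'^{(g)}_{a'}\js{a'}e\Bigr| .
\]
Apply Cauchy's inequality in $g$ and $e$, and then Theorem \ref{sieve}. Since
$\sum_g\|x^{(g)}\|^2\ll Y^\vep\|x\|^2$, we obtain
\[
\|M_i\|^2\ll Y^\vep\frac{(A_j+N_i)(A_l+N_i)}{N_i}
\ll\frac{Y^\vep A_jA_l}{\min(N_i,A_j,A_l)},
\]
where (\ref{length}) was used in the last step. This proves the bound for $T$.

To treat $T^0$, replace $A_1$ by $Y^2A_1$ and leave all the other data unchanged.
Call the new sums $T_*$ and $T_*^0$. Then $T_*^0=Y^2T^0$. We have
$N_1N_2N_3\ll Y^{1+\vep}$, so Lemma \ref{mellin} gives
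$T_*-T_*^0\ll Y^{2+\vep}$. The bound just proved gives
$T_*\ll Y^{3+\vep}\min(N_i,A_j,A_l)^{-1/2}$. Dividing by $Y^2$ we get the bound for
$T^0$.
\end{proof}

\begin{prop}\label{balprop}
If $A_1\le Y^{3/5}$ then $S-S^0\ll Y^{9/10+\vep}$.
\end{prop}
\begin{proof}
We have $A_2\ge(A_2A_3)^{1/2}\ge Y^{1/5}$, and it is enough to prove the same bound
for $T-T^0$. It follows from Lemma \ref{operator} if
$\min(N_i,A_j,A_l)\ge Y^{1/5}$ for some $i$. Suppose that there is no such $i$.
Then $N_3<Y^{1/5}$. If $A_3\ge Y^{1/5}$ then also $N_1,N_2<Y^{1/5}$. If
$A_3<Y^{1/5}$ then (\ref{length}) gives
$N_1N_2\ll Y^\vep(YA_3)^{1/2}\le Y^{3/5+\vep}$. In both cases
$N_1N_2N_3\ll Y^{4/5+\vep}$, and the bound follows from Lemma \ref{mellin}.
\end{proof}

\begin{cor}
Condition \ref{boxcond} holds.
\end{cor}
\begin{proof}
We may assume that $Y$ is large. If $A_1\le Y^{3/5}$ then $A_2>2$ and Proposition
\ref{balprop} applies. Otherwise $A_2A_3/A_1^2\le Y^{-4/5}$ and we use Proposition
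\ref{poissonprop}. In either case $S-S^0\ll Y^{9/10+\vep}$, while
$S^0\ll Y^{7/8+\vep}$ by Proposition \ref{diagprop}.
\end{proof}

\section{Computation of the local factors}\label{local}

It remains to identify the main term when one of the variables is fixed. In this
section implied constants may depend on $c$ and on the test functions.

\begin{prop}
Condition \ref{maincond} holds.
\end{prop}
\begin{proof}
Take $A_3=c$, and choose $\phi_3$ with $\phi_3(a_3/c)=[a_3=c]$. The sum in question
is then $S$, and $Y\ll A_2^4$. By Proposition \ref{poissonprop},
$S=S^0+o(A_1A_2)$.

Decompose $S^0$ into sums $T^0$ as in section \ref{balanced}. In $T^0$ we have
$e_2=e_3$ and $a_3=c$. We apply Mellin inversion to the sum over $a_2$. As in the
proof of Lemma \ref{mellin}, each Dirichlet series which occurs is
$L(z_2,\psi_2)$ times a function which is holomorphic and $O(Y^\vep)$ for
$\re(z_2)\ge1/2+\eta$. By (\ref{lambda}) and (\ref{length}), the integral over that
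line contributes
\[
\ll Y^\vep A_1A_2^{1/2}\sum_{e_1,e_3}\frac{\Lambda(e_1e_3)}{e_3\sqrt{e_1}}
\ll Y^\vep A_1A_2^{1/2}N_1^{1/2}\ll Y^\vep A_1A_2^{3/4}.
\]
There is a residue at $z_2=1$ only when $e_1=e_2=e_3$. We collect these residues
and undo the decomposition. Since $d_1d_2d_3$ is a square, the Jacobi symbols
reduce to conditions of coprimality, and we find that
\[
S=\iint\Theta(x,y)\phi_1(x/A_1)\phi_2(y/A_2)\,dx\,dy+o(A_1A_2),
\]
where
\[
\Theta(x,y)=\sum_n\frac{\sigma(n)}{\sqrt{n_1n_2n_3}}
V_1\Bigl(\frac{n_1}{\sqrt{yc}}\Bigr)V_2\Bigl(\frac{n_2}{\sqrt{xc}}\Bigr)
V_3\Bigl(\frac{n_3}{\sqrt{xy}}\Bigr).
\]
In this sum $n_1,n_2,n_3$ have the same square free part and $(n_1n_2,c)=1$. The
factor $\sigma(n)$ is the density of the pairs $(a_1,a_2)$ in the given classes
modulo $8$ for which $a_1a_2c$ is square free and
$(a_1,n_2n_3)=(a_2,n_1n_3)=1$. Thus
\[
\sigma(n)=\frac1{64}\prod_{p\ne2}(1-p^{-1})^2
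\Bigl(1+\frac{[p\nmid cn_2n_3]+[p\nmid cn_1n_3]}p\Bigr).
\]

The series $64\sum_n\sigma(n)\prod_in_i^{-1/2-u_i}$ is an Euler product over the
odd primes. Its factor at $p\mid c$ is $(1-p^{-1})^2(1-y_3^2)^{-1}$. At
$p\nmid2c$ it is
\[
(1-p^{-1})^2\Bigl(\frac{1+y_1y_2y_3}{\prod_i(1-y_i^2)}
+\frac{p^{-1}}{1-y_1^2}+\frac{p^{-1}}{1-y_2^2}\Bigr).
\]
On multiplication by $\prod_i(1-y_i^2)$ these become $R_p'(u)$ and $R_p(u)$.
Therefore
\[
\Theta(x,y)=\frac1{(2\pi i)^3}\int_{(1)}\int_{(1)}\int_{(1)}
B(u)R(u;c)x^{v_1}y^{v_2}c^{v_3}\frac{du_1\,du_2\,du_3}{(u_1u_2u_3)^2}.
\]
Move the three contours in turn to real part $-1/8$. The triple residue at the
origin is $P_c(x,y)$. In every other term at least one variable has real part
$-1/8$ and none has positive real part. These terms are
$O(A_2^{-1/16+\vep})$ on the support of the integral, which proves the
proposition.
\end{proof}

Both conditions of section \ref{plan} have now been verified, so the proofs of
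Theorems \ref{main1} and \ref{main2} are complete.

\end{document}
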